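# SUSLIN'S CONJECTURE ON $SK_1$ OVER COMPLETE DISCRETELY VALUED FIELDS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the reduced Whitehead group of every central simple algebra over a complete discretely valued field of dimension at most 3 is trivial. The algebra may be wildly ramified and the residue field imperfect. When the degree is a power of the residue characteristic, we also show that a unit is a reduced norm exactly when its Rost invariant vanishes.

**Plan.**

Introduction.
1. Reduced norms over complete fields: kernel and image.
2. Topological cyclic homology of maximal orders: equal characteristic.
3. Topological cyclic homology of maximal orders: mixed characteristic.
4. Applications.

## Introduction.

Let $F$ be a field and $A$ a central simple $F$-algebra. The kernel of the reduced norm $\mathrm{Nrd}:K_1(A)\to F^*$ is the reduced Whitehead group $SK_1(A)$. The image lies in the *Rost kernel*
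$$R(A)=\{\lambda\in F^*:(\lambda)\cup[A]=0\text{ in }\mathrm H^3(F,\mathbf Q/\mathbf Z(2))\}.$$

We write $\dim_pF$ for Kato's $p$-dimension. If $p\ne\operatorname{char}F$, it is $\mathrm{cd}_pF$. Otherwise it is the least $i$ such that $[F:F^p]\le p^i$ and $\mathrm H^{i+1}(F',\mathbf Z/p(i))=0$ for all finite $F'/F$. The group $SK_1$ vanishes in dimension at most 2 (Yanchevskii; see [GB]), and Platonov [Pl] showed that it need not vanish in dimension 4. This leaves the following

**Question.** *Is $SK_1(A)$ trivial when $F$ has dimension 3?*

Suslin [Su] raised it for algebras of index $p^2$. The affirmative statement for all indices is known as Suslin's conjecture in dimension 3. The closest earlier results are the following.

*Known cases.* 1) In degree 4 and characteristic $\ne2$, the answer is affirmative by theorems of Rost and Merkurjev (see [Me]).

2) Soman [So] proved the conjecture for henselian fields whose value group is not $p$-divisible, for algebras of $p$-power index, provided that $p$ is *not* the residue characteristic. Bhaskhar [Bh] treated algebras of prime exponent over function fields of $p$-adic curves, also under tameness assumptions.

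3) Matsukawa [Ma] recently proved it for two-dimensional local fields, including the wild case, for which he uses topological cyclic homology.

4) The equality $R(A)=\mathrm{Nrd}(A^*)$ holds in square-free index ([MS], [Gi]) and over two-dimensional local fields [K1]. Over more general henselian fields of dimension 3, the Rost kernel has been studied for tame algebras ([PPS], [HuW]).

We settle the conjecture for all complete discretely valued fields (Theorem 1.1), and we describe the Rost kernel in the wild case (Theorem 1.2). In the new case the residue field $k$ is any field of characteristic $p$ with $\dim_pk\le2$, for instance the function field of a surface over $\overline{\mathbf F}_p$. We do not prove the conjecture for arbitrary fields.

The tame proofs rest on the congruence theorem, which says that principal units of reduced norm 1 are products of commutators. Its proof is not available for wild algebras. We use instead a sharp Lichtenbaum–Quillen bound for maximal orders (Theorem 1.3). The point is that the associated graded ring of a division algebra, however wild, is an Azumaya algebra over a regular commutative ring. Its topological Hochschild homology therefore obeys the same bounds as in the commutative case.

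The logarithmic theory that we use is due to Hesselholt and Madsen [HM]. It was applied to division algebras over local fields in [HLL]. Passing to an associated graded ring to prove a Lichtenbaum–Quillen property is an idea of Hahn and Wilson [HW]. Filtered computations of $v_1$ for commutative rings appear in [LW] and [AKN], and sharp bounds for commutative regular rings in [BM].

# 1 Reduced norms over complete fields: kernel and image.

From now on $F$ is a complete discretely valued field, with valuation ring $O$, uniformizer $\pi$ and residue field $k$. For a central division $F$-algebra $D$, we denote by $\Lambda$ its maximal order, by $\mathfrak m=\Pi\Lambda$ the radical, and by $E=\Lambda/\mathfrak m$ the residue algebra. The index and period of $E$ are taken over its center.

**1.1. Theorem.** *Let $A$ be a central simple $F$-algebra. If $\dim_pF\le3$ for every prime $p$ dividing $\operatorname{ind}A$, then $SK_1(A)=1$.*

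**1.2. Theorem.** *Let $p=\operatorname{char}k>0$ and $\dim_pF\le3$, and let $D$ have $p$-power degree. Then*
$$R(D)\cap O^*=\mathrm{Nrd}(\Lambda^*),$$
*and $R(D)/\mathrm{Nrd}(D^*)$ is cyclic of order dividing $\operatorname{ind}E/\operatorname{per}E$.*

By primary decomposition, it suffices to prove Theorem 1.1 for a division algebra $D$ of $p$-power degree $n$. If $p\ne\operatorname{char}k$, this is done in [So] when $\mathrm{cd}_pF=3$ and in [GB] when $\mathrm{cd}_pF\le2$. So we assume $p=\operatorname{char}k$. Kato's formula $\dim_pF=\dim_pk+1$ [K2] gives $\dim_pk\le2$.

All spectra $TC$, $TC^-$, $TP$ are $p$-completed. For a spectrum $Y$ we write $Y\le m$ if $\pi_jY=0$ for $j>m$. A bar denotes coefficients in $\mathbf Q_p/\mathbf Z_p$, so that there is an exact Bockstein sequence
$$0\to\pi_jY\otimes\mathbf Q_p/\mathbf Z_p\to\bar\pi_jY\to(\pi_{j-1}Y)[p^\infty]\to0 .$$

By Quillen's localization theorem, $K(D)$ is the cofiber of the transfer $K(E)\to K(\Lambda)$. Let $TC(\Lambda|D)$ be the cofiber of the transfer $TC(E)\to TC(\Lambda)$. Put
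$$L(D)=\begin{cases}L_{K(1)}TC(\Lambda|D)&\text{if }\operatorname{char}F=0,\\ TC(D)&\text{if }\operatorname{char}F=p.\end{cases}$$
The following bound is proved in Sections 2 and 3. It needs no hypothesis on $\dim_pF$.

**1.3. Theorem.** *Suppose that $[k:k^p]=p^{d-1}<\infty$. Then the fiber $\Theta$ of $TC(\Lambda|D)\to L(D)$ satisfies $\Theta/p\le d-3$.*

To apply it we need three lemmas. Let $A$ be a central division algebra of $p$-power degree $m$ over a field $\kappa$ with $\dim_p\kappa<\infty$. Put $K^{et}(A)=L_{K(1)}K(A)$ if $\operatorname{char}\kappa\ne p$, and $K^{et}(A)=TC(A)$ otherwise. Étale hyperdescent and the computation over a separable closure ([CM], [GH]), together with Morita invariance, give a spectral sequence
$$\mathrm H^s(\kappa,\mathbf Q_p/\mathbf Z_p(j))\Longrightarrow\bar K^{et}_{2j-s}(A).\tag{1}$$
It is compatible with products by classes coming from $\kappa$. In characteristic $p$ we use $\mathbf Z/p^r(j)=W_r\Omega^j_{\log}[-j]$. The terms with $s>\dim_p\kappa$ vanish. For $s=j\le2$ the term is $K_j(\kappa)\otimes\mathbf Q_p/\mathbf Z_p$, by the theorems of Merkurjev–Suslin and Bloch–Gabber–Kato.

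**1.4. Lemma.** *a) The map $K(\kappa)\to K(A)$ is a rational equivalence. It induces multiplication by $m$ on the initial terms of (1).*

*b) Let $\varepsilon_A\in\bar K_0(A)$ be the class of the module $A$, tensored with $1/m$. It is represented in (1) by $\pm[A]\in\mathrm H^2(\kappa,\mathbf Q_p/\mathbf Z_p(1))$.*

*c) If $\operatorname{char}\kappa\ne p$, the differential $\mathrm H^0(\kappa,\mathbf Q_p/\mathbf Z_p(1))\to\mathrm H^3(\kappa,\mathbf Q_p/\mathbf Z_p(2))$ sends $\zeta$ to $\pm(\zeta)\cup[A]$.*

*Proof.* Both composites of $K(\kappa)\to K(A)$ with the transfer are multiplication by $m^2$. Over a splitting field, $A$ is a sum of $m$ simple modules. This gives a).

The étale sheaf associated with $\tau_{\le1}K(A\otimes-)$ is an extension of $\mathbf Z$ by $\mathbf G_m[1]$. Its fiber over $1$ is the gerbe of simple modules, whose class is $\pm[A]$. The module $A$ is a section over $m$, so it defines a lift of this class to $\mathrm H^2(\kappa,\mu_m)$. The image of this lift represents $\varepsilon_A$, which gives b).

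After $p$-completion the same extension gives $d_3(1)=\pm\delta[A]\in\mathrm H^3(\kappa,\mathbf Z_p(1))$, where $\delta$ is the Bockstein. By the Leibniz rule, $d_3(\zeta)=\pm\zeta\cup\delta[A]=\pm\delta(\zeta)\cup[A]$. Finally, $\delta(\zeta)$ is the Kummer class $(\zeta)$. ∎

In the rest of this section we assume $\dim_pF\le3$, so that $d\le3$. Let $N$ be the fiber of $K(E)\to TC(E)$.

**1.5. Lemma.** *We have $\bar\pi_1N=\bar\pi_2N=0$. The map $\bar\pi_0N\to\bar K_0(E)$ is injective, and its image is cyclic of order $\operatorname{ind}E/\operatorname{per}E$.*

*Proof.* Let $\kappa$ be the center of $E$ and $m=\deg E$. Since $\dim_p\kappa\le2$, the map $\mathrm{Nrd}:K_1(E)\to\kappa^*$ is injective [GB, Theorem 1.1] and surjective [Gi]. In particular $K_1(E)$ has no $p$-torsion. By (1), $\bar K_3^{et}(E)=0$, and $\bar K_j^{et}(E)=K_j(\kappa)\otimes\mathbf Q_p/\mathbf Z_p$ for $j=1,2$.

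For $j=1,2$ consider
$$K_j(\kappa)\otimes\mathbf Q_p/\mathbf Z_p\xrightarrow{\ i\ }K_j(E)\otimes\mathbf Q_p/\mathbf Z_p=\bar K_j(E)\to\bar K_j^{et}(E).$$
By Lemma 1.4 a), $i$ is surjective and the composite is multiplication by $m$. If $a=\mathrm{Nrd}(y)\in\kappa^*$, then $a$ maps to $my$ in $K_1(E)$, and a symbol $\{a,b\}$ maps to $m\{y,b\}$. So $i$ kills $K_j(\kappa)\otimes\frac1m$, which is the kernel of multiplication by $m$. Hence the second arrow is bijective.

For $j=0$, the kernel of the rank map on $\bar K_0(E)$ is generated by $\varepsilon_E$, which has order $m$. By Lemma 1.4 b), its image in $\bar K_0^{et}(E)$ has order $\operatorname{per}E$. The long exact sequence now gives the lemma. ∎

Put $K^c(\Lambda)=\lim_rK(\Lambda/\pi^r)$, and let $K^c(D)$ be the cofiber of $K(E)\to K(\Lambda)\to K^c(\Lambda)$. Thus $K^c(D)$ is the pushout of $K(D)\leftarrow K(\Lambda)\to K^c(\Lambda)$.

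Fix a separable maximal subfield $F'\subset D$, with valuation ring $O'$. The embedding $\Lambda\to\mathrm{End}_{O'}(\Lambda)=M_n(O')$ induces a map $K^c(D)\to K^c(F')$.

**1.6. Lemma.** *a) The reduced norm extends to a homomorphism $K_1^c(D)\to K_1^c(F')\to F'^*$ with image $\mathrm{Nrd}(D^*)$.*

*b) The map $SK_1(D)\to K_1^c(D)$ is injective.*

*Proof.* Since $K_0(\Lambda)\to K_0(D)$ is injective, we have an exact sequence
$$K_1(\Lambda)\to K_1(D)\oplus K_1^c(\Lambda)\to K_1^c(D)\to0,$$
and similarly for $F'$. The determinants modulo $\pi^r$ therefore define $K_1^c(F')\to F'^*$. Every element of $K_1(\Lambda/\pi^r)$ comes from $\Lambda^*$, so $K_1^c(\Lambda)$ is mapped into the closure of $\mathrm{Nrd}(\Lambda^*)$. This group contains $N_{F'/F}(O'^*)$, so it is open and closed in $O^*$. This proves a).

Let $x\in SK_1(D)$ die in $K_1^c(D)$. Then $x$ comes from an element of $K_1(\Lambda)$ which dies in every $K_1(\Lambda/\pi^r)$. So for every $r$ it has a representative in $\mathrm{SL}_1(D)\cap(1+\pi^r\Lambda)$.

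It remains to see that $[D^*,D^*]$ is open in $\mathrm{SL}_1(D)$. Take a basis $(a_i)$ of $D$. The differential of $(y_i)\mapsto\prod[a_i,y_i]$ at the identity has image $\sum(\mathrm{Ad}\,a_i-1)D=\operatorname{Ker}(\mathrm{Trd})$. This is the Lie algebra of the smooth group $\mathrm{SL}_1(D)$, so the implicit function theorem applies. ∎

**1.7. Proposition.** *The cyclotomic trace induces a map $K^c(D)\to L(D)$ with the following properties.*

*a) $\bar K_2^c(D)\to\bar\pi_2L(D)$ is bijective.*

*b) The boundary $\partial:\bar K_1^c(D)\to\bar K_0(E)$ embeds the kernel of $\bar K_1^c(D)\to\bar\pi_1L(D)$ into a cyclic group of order $\operatorname{ind}E/\operatorname{per}E$.*

*c) If $\operatorname{char}F=0$, then $L(D)=L_{K(1)}K^c(D)$.*

*Proof.* The ring $O$ is noetherian and $O/p$ is finite over its subring of $p$-th powers. By [DuM], the $O$-modules $\pi_i(THH(O)/p)$ are then finitely generated, and
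$$\{THH(O)/(p,\pi^r)\}_r\to\{THH(O/\pi^r)/p\}_r$$
is a pro-isomorphism on homotopy groups. Both facts pass to $\Lambda$. Indeed,
$$THH(\Lambda/\pi^r)=THH(\Lambda)\otimes_{THH(O)}THH(O/\pi^r),$$
and $THH(\Lambda)\otimes_{THH(O)}O=HH(\Lambda/O)$ has finitely generated homotopy groups. Hence $THH(\Lambda)/p=\lim THH(\Lambda/\pi^r)/p$, and so $TC(\Lambda)=\lim TC(\Lambda/\pi^r)$.

We obtain a map $K^c(\Lambda)\to TC(\Lambda)$. The fiber of the trace is $p$-adically invariant under nilpotent extensions [Mc], so the fiber of this map is $p$-adically $N$. The fiber $\Psi$ of $K^c(D)\to TC(\Lambda|D)$ therefore sits, $p$-adically, in a cofiber sequence $N\to N\to\Psi$. Since $N$ is a $K(\mathbf F_p)$-module, it is $K(1)$-acyclic. This gives c).

By Lemma 1.5, $\bar\pi_2\Psi=0$, and the composite $\bar\pi_1\Psi\to\bar\pi_0N\to\bar K_0(E)$ is injective. This composite equals
$$\bar\pi_1\Psi\to\bar K_1^c(D)\xrightarrow{\ \partial\ }\bar K_0(E).$$
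So a) and b) hold with $TC(\Lambda|D)$ in place of $L(D)$. By Theorem 1.3, $\bar\pi_j\Theta=0$ for $j\ge1$. Hence $TC(\Lambda|D)\to L(D)$ is bijective on $\bar\pi_2$ and injective on $\bar\pi_1$. ∎

Note that in either characteristic $K(D)\to L(D)$ factors through $K^{et}(D)$.

*Proof of Theorem 1.1.* Let $x\in SK_1(D)$. It is killed by $n$, so it is the Bockstein of some $\tilde x\in\bar K_2(D)$. The only terms of total degree 2 in (1) are
$$\mathrm H^0(F,\mathbf Q_p/\mathbf Z_p(1))=\mu_{p^\infty}(F)\quad\text{and}\quad\mathrm H^2(F,\mathbf Q_p/\mathbf Z_p(2)).$$
The image of $\tilde x$ in the first is computed over a separable closure, and equals $\mathrm{Nrd}(x)=1$. The second is the divisible group $K_2(F)\otimes\mathbf Q_p/\mathbf Z_p$.

By Lemma 1.4 a), we can thus change $\tilde x$ by an element coming from $K_2(F)\otimes\mathbf Q_p/\mathbf Z_p$ so that it dies in $\bar K_2^{et}(D)$. This does not change $x$. Now $\tilde x$ dies in $\bar K_2^c(D)$ by Proposition 1.7 a). Hence $x$ dies in $K_1^c(D)$, and $x=1$ by Lemma 1.6 b). ∎

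*Proof of Theorem 1.2.* a) We first show that every $\zeta\in\mu_{p^\infty}(F)\cap R(D)$ is a reduced norm. We may assume $\operatorname{char}F=0$.

By Lemma 1.4 c), $\zeta$ survives in (1) to a class $\xi\in\bar K_2^{et}(D)$. By Proposition 1.7 a), some $w\in\bar K_2^c(D)$ has the same image as $\xi$ in $\bar\pi_2L(D)$. Over $F'$, the two terms displayed above show that $\xi$ comes from a class $w'\in\bar K_2(F')$ with Bockstein $\zeta$. By Proposition 1.7 c), $w$ and $w'$ have the same image in $\bar\pi_2L(F')$. By 1.7 a) applied to $F'$, they agree in $\bar K_2^c(F')$. So the Bockstein of $w$ has reduced norm $\zeta$, and $\zeta\in\mathrm{Nrd}(D^*)$ by Lemma 1.6 a).

b) Let $\lambda\in R(D)$, and let $[\lambda]$ be its class in $K_1(D)$. Put
$$y(\lambda)=[\lambda]\otimes\tfrac1n=\lambda\cdot\varepsilon_D\in\bar K_1(D).$$
By Lemma 1.4 b), it is represented in (1) by $\pm(\lambda)\cup[D]=0$. There are no terms of higher filtration, so $y(\lambda)$ dies in $\bar K_1^{et}(D)$. By Proposition 1.7 b), $\rho(\lambda)=\partial y(\lambda)$ defines a homomorphism from $R(D)$ to a cyclic group of order $\operatorname{ind}E/\operatorname{per}E$. It vanishes on units.

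It remains to show that $\operatorname{Ker}\rho\subset\mathrm{Nrd}(D^*)$. If $\rho(\lambda)=0$, then $y(\lambda)$ dies in $\bar K_1^c(D)$, again by 1.7 b). So $p^j([\lambda]-nw)=0$ for some $j$ and some $w\in K_1^c(D)$. Taking reduced norms, we find $\lambda=\zeta\,\mathrm{Nrd}(w)$ with $\zeta\in\mu_{p^\infty}(F)$. Here $\mathrm{Nrd}(w)\in\mathrm{Nrd}(D^*)$ by Lemma 1.6 a). Thus $\zeta\in R(D)$, and a) finishes the proof. ∎

# 2 Topological cyclic homology of maximal orders: equal characteristic.

In this section and the next we assume only that $\operatorname{char}k=p$ and $[k:k^p]=p^{d-1}$. The lemmas of this section hold in both characteristics.

**2.1. Theorem.** *If $\operatorname{char}F=p$, then $\Theta/p\le d-3$.*

We use decreasing filtrations indexed by $\mathbf Z$. For a filtered ring, the cyclic bar construction in filtered spectra gives a filtered spectrum $X$ with $S^1$-action. Its colimit is $THH$ of the underlying ring, and its associated graded is $THH$ of the associated graded ring. The Tate diagonal gives multiplicative, equivariant Frobenius maps
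$$\varphi:X^w\to(X^{pw})^{tC_p}.$$
See [NS] and [AMMN, Appendix A]; the sign of $w$ plays no role in the construction. It applies equally to categories enriched in filtered spectra, and it is Morita invariant.

Define filtered rings by
$$D^w=\mathfrak m^w,\qquad\Lambda^w=\mathfrak m^{\max(w,0)},\qquad E^w=E\ \ (w\le0),\qquad E^w=0\ \ (w>0).$$
Let $X$ be the filtered $THH$ of $D^\bullet$. Each $X^w$ is connective, and $X^0$ is a cyclotomic spectrum. We have $\operatorname{gr}X=THH(G)$, where $G=\bigoplus_{w\in\mathbf Z}\mathfrak m^w/\mathfrak m^{w+1}$.

**2.2. Lemma.** *We have $TC(X^0)=TC(\Lambda|D)$, compatibly with the maps to $TC(D)$.*

*Proof.* The filtered $\Lambda^\bullet$-module $E^\bullet$ is the cofiber of $\Pi:\Lambda^{\bullet-1}\to\Lambda^\bullet$. So it is perfect and is killed by $-\otimes_{\Lambda^\bullet}D^\bullet$. We get maps of filtered cyclotomic spectra
$$THH(E^\bullet)\to THH(\Lambda^\bullet)\to X$$
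with a null-homotopy of the composite. In filtration $0$ the first map is the transfer $THH(E)\to THH(\Lambda)$. We must show that in filtration $0$ we have a cofiber sequence, and this can be checked on underlying spectra.

Since $D^\bullet\otimes_{\Lambda^\bullet}D^\bullet=D^\bullet$, the fiber of the second map is $J=\Sigma^{-1}THH(\Lambda^\bullet;D^\bullet/\Lambda^\bullet)$. The bimodule $D^\bullet/\Lambda^\bullet$ is built from the $E$-bimodules $M_j=\mathfrak m^{-j}/\mathfrak m^{1-j}$, $j\ge1$, placed in weight $-j$. We have
$$THH(\Lambda^\bullet;M_j)=THH\big(E;\,M_j\otimes_E(E^\bullet\otimes_{\Lambda^\bullet}E^\bullet)\big).$$
Here $E^\bullet\otimes_{\Lambda^\bullet}E^\bullet$ is built from $E$ in weight $0$ and $\Sigma\,\mathfrak m/\mathfrak m^2$ in weight $1$. So only $j=1$ contributes to $J^0$.

Now $\Sigma^{-1}M_1$ is the $\Lambda^\bullet$-dual of $E^\bullet$. By the description of the transfer as a trace [CP], the map $THH(E^\bullet)\to J$ is the composite
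$$THH(E^\bullet)\to THH\big(E^\bullet;\mathrm{REnd}_{\Lambda^\bullet}(E^\bullet)\big)\simeq THH(\Lambda^\bullet;\Sigma^{-1}M_1)\to J.$$
The first arrow is induced by the unit of $\mathrm{REnd}$, whose cofiber has weight $-1$. Thus both arrows are equivalences in filtration $0$. ∎

We recall from [NS, IV.4] and [BMS] that $\pi_*THH(\mathbf F_p)=\mathbf F_p[u]$ and $\pi_*TC^-(\mathbf F_p)=\mathbf Z_p[u,t]/(ut-p)$, with $|u|=2$ and $|t|=-2$. For an equivariant $THH(\mathbf F_p)$-module $Y$,
$$Y^{hS^1}/t=Y,\qquad Y^{tC_p}=Y^{tS^1}/p=(Y/u)^{tS^1}.\tag{2}$$
For an $\mathbf F_p$-algebra $H$ we have $THH(H)/u=HH(H/\mathbf F_p)$.

**2.3. Lemma.** *a) The module $\pi_*\operatorname{gr}^wX$ has no $u$-torsion, and $(\operatorname{gr}^wX)/u\le d$.*

*b) If $p\nmid w$, then $(\operatorname{gr}^wX)^{tC_p}=0$.*

*c) For all $w$, the Frobenius induces $(\operatorname{gr}^wX)[1/u]\simeq(\operatorname{gr}^{pw}X)^{tC_p}$. The fiber of $\varphi:\operatorname{gr}^wX\to(\operatorname{gr}^{pw}X)^{tC_p}$ is $\le d-3$.*

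*Proof.* Let $B\to B'$ be a flat map of commutative $\mathbf F_p$-algebras which is relatively perfect, that is, whose relative Frobenius is an isomorphism. Let $H$ be a $B$-algebra with $HH(H/\mathbf F_p)$ bounded. We claim that the map
$$\varphi:THH(H)[1/u]\to THH(H)^{tC_p}\tag{3}$$
commutes with the base change $B\to B'$, where $B$ acts on the target through $\varphi$. For the source, this follows from the vanishing of the cotangent complex of $B'/B$. By (2), the target is computed by the Tate spectral sequence of $HH(H/\mathbf F_p)$. This has finitely many rows, and $B$ acts on them through $b\mapsto b^p$. By relative perfectness the base change map is an isomorphism on the initial page, which proves the claim.

The ring $G$ is a graded division ring, finite over the central subring $k[\pi^{\pm1}]$. So it is an Azumaya algebra over its center $Z=\ell[y^{\pm1}]$, where $\ell/k$ is finite (see [TW]). Choose a faithfully flat étale $Z$-algebra $Z'$ over which $G$ is a matrix algebra. A $p$-basis of $\ell$, together with $y$, gives a flat, relatively perfect map $P=\mathbf F_p[x_1,\dots,x_d]\to Z'$.

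For $H=P$, Hesselholt's theorems say that $\pi_*THH(P)=\Omega_P^*[u]$ and that (3) is an equivalence (see [BMS, Section 8]). In particular $\pi_*THH(P)$ has no $u$-torsion and $THH(P)/u\le d$. These two properties and the equivalence (3) pass to $Z'$ by the claim. They pass to $G\otimes_ZZ'$ by Morita invariance, and to $G$ by the claim and faithful flatness. This proves a).

By (2) and a), $(-)^{tC_p}$ commutes with the sum $THH(G)=\bigoplus_w\operatorname{gr}^wX$. Since $\varphi$ multiplies weights by $p$, we obtain b) and the equivalence in c). By a), the cofiber of $\operatorname{gr}^wX\to(\operatorname{gr}^wX)[1/u]$ is $\le d-2$. ∎

For $Y$ bounded below, write $TC^-(Y)=Y^{hS^1}$ and $TP(Y)=Y^{tS^1}=(Y^{tC_p})^{hS^1}$, after $p$-completion. We enlarge $TC(X^0)$ by allowing poles. For $a\ge0$ put
$$T_a=\operatorname{fib}\big(\varphi-\mathrm{can}:TC^-(X^{-a})\to TP(X^{-pa})\big).$$
Thus $T_0=TC(\Lambda|D)$.

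**2.4. Lemma.** *The cofiber $T_a/T_0$ is $\le d-3$ for every $a\ge0$.*

*Proof.* It suffices to treat $T_a/T_{a-1}$ for $a\ge1$. This is the fiber of
$$\varphi-\mathrm{can}:TC^-(\operatorname{gr}^{-a}X)\to TP(X^{-pa}/X^{-pa+p}).$$
By Lemma 2.3 b), the target maps by an equivalence to $TP(\operatorname{gr}^{-pa}X)$. The composite of $\mathrm{can}$ with this equivalence is null, because $-a>-pa$. So $T_a/T_{a-1}$ is the spectrum of homotopy $S^1$-fixed points of the fiber in Lemma 2.3 c). Homotopy fixed points preserve upper bounds. ∎

*Proof of Theorem 2.1.* Here all $X^w$ are equivariant $THH(\mathbf F_p)$-modules. For such a module $Y$, the relation $p=ut$ and (2) give a cofiber sequence
$$\Sigma^2Y\to TC^-(Y)/p\to(Y/u)^{hS^1}.$$
By Lemma 2.3 a), $(X^{-a}/X^0)/u\le d$ for all $a$. Homotopy fixed points commute with filtered colimits that are uniformly bounded above. So $TC^-(-)/p$ commutes with $\operatorname{colim}_aX^{-a}=THH(D)$. The same holds for $TP(-)/p$, since homotopy orbits commute with all colimits.

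Hence $TC(D)/p=\operatorname{colim}T_a/p$. By Lemma 2.4, the cofiber of $T_0/p\to TC(D)/p$ is $\le d-2$. ∎

# 3 Topological cyclic homology of maximal orders: mixed characteristic.

Now let $\operatorname{char}F=0$, and define $e$ by $p\Lambda=\mathfrak m^e$. We show that dividing by $v_1$ amounts, up to a bounded error, to allowing a pole of order $e$.

**3.1. Theorem.** *If $\operatorname{char}F=0$, then $\Theta/p\le d-3$.*

Let $\mathbf S$ be the sphere spectrum. Put $V=\mathbf S/p$ and $c=1$ if $p$ is odd. Put $V=\mathbf S/2\otimes\mathbf S/\eta$ and $c=3$ if $p=2$. The cells of $V$ lie in dimensions $0,\dots,c$. We write $H_*$ for homology with coefficients in $\mathbf F_p$, and read $P^1$ as $Sq^2$ when $p=2$.

By Adams for odd $p$, and by Davis and Mahowald [DaM] for $p=2$, there is a $v_1$-self-map $v:\Sigma^{2p-2}V\to V$ with the following properties. It is zero on $H_*$. On the homology of its cofiber $W$, the operation $Q_1=\pm[Q_0,P^1]$ induces an isomorphism from the quotient $H_*(\Sigma^{2p-1}V)$ onto the subspace $H_*V$. The integral homology of $\operatorname{End}V$ is killed by $p$, so $\mathbf Z\otimes v$ is null. We fix a null-homotopy $h$.

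Filter $\mathbf Z$ $p$-adically, giving $p$ the weight $e$. The associated graded ring is $\mathbf F_p[z]$, where $z$ is the class of $p$. Let $U$ be the filtered $THH$ of this filtered ring. Then $X$ is a $U$-module, compatibly with Frobenius. We have
$$U^0=THH(\mathbf Z),\qquad U^0/U^e=THH(\mathbf F_p),\qquad\pi_*\operatorname{gr}^eU=\mathbf F_p[u]\,z\oplus\mathbf F_p[u]\,dz,$$
where $|z|=0$ and $|dz|=1$.

**3.2. Lemma.** *The image of $v$ in $\pi_{2p-2}(TC(U^0)\otimes\operatorname{End}V)$ lifts to a class $\tilde v\in\pi_{2p-2}(TC(U^e)\otimes\operatorname{End}V)$ whose image in $\pi_{2p-2}(\operatorname{gr}^eU\otimes\operatorname{End}V)$ is*
$$\bar v=zM+dz\,M',\qquad M,M'\in\mathbf F_p[u]\otimes\operatorname{End}(H_*V),$$
*with $M$ invertible over $\mathbf F_p[u^{\pm1}]$.*

*Proof.* a) There are two maps of ring spectra $\mathbf Z\to THH(\mathbf F_p)$:
$$\iota_1:\mathbf Z\to THH(\mathbf Z)\to THH(\mathbf F_p),\qquad\iota_2:\mathbf Z\to\mathbf Z_p=\tau_{\ge0}TC(\mathbf F_p)\to THH(\mathbf F_p).$$
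Their difference is a map $\Delta:\mathbf Z/\mathbf S\to THH(\mathbf F_p)=\bigoplus_i\mathbf F_pu^i$. Its components lie in $\mathrm H^{2i}(\mathbf Z/\mathbf S;\mathbf F_p)$. This group is zero for $i<p-1$ and is spanned by $P^1$ for $i=p-1$. Let $bP^1$ be the component for $i=p-1$.

We claim that $b\ne0$. Compose with
$$THH(\mathbf F_p)\xrightarrow{\ \varphi\ }THH(\mathbf F_p)^{tC_p}\to\mathbf F_p^{tC_p}=\prod_j\Sigma^j\mathbf F_p .$$
Then $\iota_2$ becomes the canonical map, which has no component in degree $2p-2$. The map $\iota_1$ becomes the Tate-valued Frobenius, whose component in that degree is $\pm P^1$ [NS, Theorem IV.1.15]. If $b$ were zero, $\Delta$ would factor through $\tau_{\ge2p}THH(\mathbf F_p)$, and these two components would agree. So $b\ne0$.

b) The spectrum $TC(U^e)$ is the fiber of $TC(\mathbf Z)\to TC(\mathbf F_p)$. Through $\mathbf Z\to TC(\mathbf F_p)$, the null-homotopy $h$ defines a lift $\tilde v$. It also defines a lift $\hat v\in\pi_{2p-1}(\mathbf Z/\mathbf S\otimes\operatorname{End}V)$ of $v$.

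The class $v$ is already null in $U^0\otimes\operatorname{End}V$, through $\mathbf Z\to THH(\mathbf Z)$. The two resulting null-homotopies in $THH(\mathbf F_p)\otimes\operatorname{End}V$ differ by
$$y=\Delta(\hat v)=\sum_{i\ge p-1}u^iy_i,\qquad y_i\in H_{2p-1-2i}(\operatorname{End}V).$$
Hence $\bar v=\pm d_1y$, where $d_1:\operatorname{gr}^0U\to\Sigma\operatorname{gr}^eU$ is the connecting map.

By naturality from the filtered ring $\mathbf Z$, we have $d_1y_i=\pm zQ_0y_i$. The element $d_1(u^i)$ has odd degree, so it is a multiple of $dz$. The Leibniz rule gives $M=\sum\pm u^iQ_0y_i$.

c) The homotopy $h$ splits $\mathbf Z\otimes W$. In the resulting decomposition $H_*W=H_*V\oplus H_*(\Sigma^{2p-1}V)$, the operation $Q_0$ is block diagonal. Up to sign, $y_{p-1}=bP^1(\hat v)$ is $b$ times the off-diagonal block of $P^1$.

On $H_*(\operatorname{End}V)=\operatorname{End}(H_*V)$, the operation $Q_0$ acts by the graded commutator. So $Q_0y_{p-1}$ is $\pm b$ times the off-diagonal block of $Q_1$, which is invertible. For $i\ge p$, the endomorphism $Q_0y_i$ strictly lowers degrees. Thus $M$ is triangular, with diagonal part $u^{p-1}$ times an invertible matrix. ∎

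Let $\alpha\in\pi_{2p-2}(TC^-(U^e)\otimes\operatorname{End}V)$ be the image of $\tilde v$. It defines an equivariant filtered map. Put
$$C^w=\operatorname{cofib}\big(\alpha:\Sigma^{2p-2}X^{w-e}\otimes V\to X^w\otimes V\big),\qquad m=d+c+2p-5 .$$

**3.3. Lemma.** *a) $C^0\le m$.*

*b) Multiplication by $\varphi(\alpha)$ is an equivalence $\Sigma^{2p-2}TP(X^{-pe})\otimes V\to TP(X^0)\otimes V$.*

*Proof.* The central element $p\in D^e$ has an inverse in $D^{-e}$. So it induces equivalences $X^w\simeq X^{w+e}$, under which the map $X^{w+e}\to X^w$ becomes multiplication by $p$. A power of $p$ kills $V$. Therefore the towers $(X^w\otimes V)_w$ and $(C^w)_w$ are pro-zero as $w\to\infty$.

On $\operatorname{gr}X$ the element $z$ is invertible and $(dz)^2=0$. By Lemma 3.2, $\bar v$ acts bijectively on $\pi_*(\operatorname{gr}X\otimes V)[1/u]$.

a) By Lemma 2.3 a), $\pi_*(\operatorname{gr}X\otimes V)$ has no $u$-torsion, and its quotient by $u$ lives in degrees $\le d+c$. So $\bar v$ is injective, and its cokernel $\pi_*\operatorname{gr}C$ is $u$-power torsion. By the snake lemma, a nonzero element of degree $j$ of this cokernel which is killed by $u$ satisfies $j+2\le d+c+2p-2$. Hence $\operatorname{gr}C\le m+1$.

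It follows that the maps $\pi_jC^{w+1}\to\pi_jC^w$ are injective for $j\ge m+1$. Since the tower is pro-zero, these groups vanish.

b) The spectra $X^w\otimes V$ are connective and have limit zero. So the filtration $(X^w)^{tC_p}\otimes V$ is complete. By Lemma 2.3 b) and c), the map induced by $\varphi(\alpha)$ on its associated graded is $\bar v$ with $u$ inverted, which is an equivalence. Hence
$$\varphi(\alpha):\Sigma^{2p-2}(X^{-pe})^{tC_p}\otimes V\to(X^0)^{tC_p}\otimes V$$
is an equivalence. Now take homotopy $S^1$-fixed points. ∎

*Proof of Theorem 3.1.* We first factor $v$ as
$$\Sigma^{2p-2}T_0\otimes V\longrightarrow\Sigma^{2p-2}T_e\otimes V\xrightarrow{\ \tilde v\ }T_0\otimes V.\tag{4}$$
We suppress $V$ and the suspension from the notation. The class $\tilde v$ consists of $\alpha$ and a homotopy $\gamma:\varphi(\alpha)\simeq\mathrm{can}(\alpha)$ in $TP(U^e)$. Multiplying $\gamma$ with $\mathrm{can}:TC^-(X^{-e})\to TP(X^{-e})$ gives a homotopy
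$$\varphi(\alpha)\cdot\mathrm{can}(-)\simeq\mathrm{can}(\alpha\cdot-)$$
of maps into $TP(X^0)$. Since $\varphi$ is multiplicative, we obtain a commutative square
$$\begin{array}{ccc}TC^-(X^{-e})&\xrightarrow{\ \varphi-\mathrm{can}\ }&TP(X^{-pe})\\ \downarrow\alpha&&\downarrow\varphi(\alpha)\\ TC^-(X^0)&\xrightarrow{\ \varphi-\mathrm{can}\ }&TP(X^0).\end{array}$$
The induced map on fibers is the second arrow of (4). Restricted to $X^0$, this is the usual formula for the action of $TC(U^0)$ on $TC(X^0)$. So the composite (4) is indeed $v$.

By Lemma 2.4, the cofiber of the first arrow of (4) is $\le(2p-2)+(d-3)+c=m$. By Lemma 3.3, the cofiber of the second is $(C^0)^{hS^1}\le m$. Hence $T_0\otimes W\le m$. Since $W$ is $K(1)$-acyclic, $L(D)\otimes W=0$, and therefore $\Theta\otimes W\le m$.

By the height one telescope theorem of Mahowald and Miller, $L(D)\otimes V=(T_0\otimes V)[1/v]$. So $\pi_*(\Theta\otimes V)$ is $v$-power torsion. A nonzero class of degree $j$ has a nonzero multiple, of degree $j'\ge j$, which is killed by $v$. That multiple lifts to a nonzero element of $\pi_{j'+2p-1}(\Theta\otimes W)$. Thus
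$$\Theta\otimes V\le m-2p+1=d+c-4 .$$

For odd $p$ this is the assertion. For $p=2$ it says $\Theta/2\otimes\mathbf S/\eta\le d-1$. Since $\eta$ is nilpotent, the same argument with $\eta$ in place of $v$ gives $\Theta/2\le d-3$. ∎

Theorems 2.1 and 3.1 together are Theorem 1.3, so the proofs of Theorems 1.1 and 1.2 are complete.

# 4 Applications.

**4.1. Corollary.** *Let $F_0$ be a henselian discretely valued field of characteristic $0$ with $\mathrm{cd}\,F_0\le3$. Then $SK_1(A)=1$ for every central simple $F_0$-algebra $A$.*

*Proof.* The completion has the same Galois group, so Theorem 1.1 applies to it. Being a product of a given number of commutators is an existential condition. By Greenberg's approximation theorem, $F_0$ is existentially closed in its completion. ∎

**4.2. Corollary.** *Let $F_0$ be either a field of characteristic $0$ with $\mathrm{cd}\,F_0\le3$, or the function field of a threefold over an algebraically closed field of any characteristic. For every central simple $F_0$-algebra $A$, the group $\mathrm{SL}_1(A)$ has weak approximation with respect to every finite set of inequivalent discrete valuations.*

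*Proof.* Every completion has dimension at most 3. By Theorem 1.1, each local point is a product of commutators of invertible elements. These elements can be approximated simultaneously in $A^*$. ∎

**4.3. Corollary.** *In the situation of Theorem 1.2, assume that period and index agree for $p$-primary Brauer classes over all finite extensions of $k$. Then the Rost invariant*
$$\mathrm H^1(F,\mathrm{SL}_1(D))=F^*/\mathrm{Nrd}(D^*)\to\mathrm H^3(F,\mathbf Q/\mathbf Z(2))$$
*is injective.* ∎

**4.4. Remarks.** 1) The assumption of Corollary 4.3 holds when $k$ is separably closed, local or global. It also holds when $k$ is the function field of a surface over an algebraically closed field [SdJ].

2) The bound in Theorem 1.2 is attained when $D$ is unramified. In that case $\pi^{\operatorname{per}E}\in R(D)$, while the valuation of every reduced norm is divisible by $\operatorname{ind}E$.

3) The number 3 in Theorem 1.1 cannot be increased. Platonov's examples are defined over the complete fields $k_0((x))((y))$, with $k_0$ a local field, and these have dimension 4.

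Discreteness of the valuation was used in an essential way in Sections 2 and 3. This leaves the following

**Question.** *Does Theorem 1.1 remain true for wild algebras over henselian fields with arbitrary value group?*
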